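# Affine curves in positive characteristic are determined by their geometric fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ and $U'$ be smooth affine curves over algebraically closed fields of characteristic $p>0$. We prove that every isomorphism $\pi_1(U)\cong\pi_1(U')$ is induced, up to conjugation, by a unique isomorphism of schemes $U\cong U'$. This answers a question of Harbater and proves, in a strong form, Tamagawa's conjecture for the étale fundamental groups of affine curves. The maximal pro-$\{p,\ell\}$ quotient already suffices, for any prime $\ell\ne p$.

## 1. Introduction

Shusterman [Sh] proved that the fundamental group of a smooth projective curve over a finite field has a balanced presentation. His introduction recalls two signs that the group encodes the curve itself. Mochizuki [Mo2], following Tamagawa's work on affine curves [T1], reconstructs the curve from its *arithmetic* fundamental group. Tamagawa [T5] shows that the *geometric* fundamental group determines it up to finitely many possibilities.

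The question behind these results is whether the geometric group alone determines a curve in characteristic $p$, with no Galois action. Harbater [Ha] asked this for affine curves. Tamagawa [T3, Conjecture 2.2] formulated it as a conjecture, now called the weak Isom-version of the Grothendieck conjecture over algebraically closed fields. To our knowledge, the best previous results are these.

* Tamagawa [T2] recovered the genus, the number of cusps and the inertia groups. He recovered the scheme for curves of genus $0$ over $\overline{\mathbb F}_p$, and later did so from the tame fundamental group [T4].
* Sarashina [Sa] treated once-punctured elliptic curves over $\overline{\mathbb F}_p$, for odd $p$.
* Only finitely many hyperbolic curves over $\overline{\mathbb F}_p$ have a given fundamental group. This is due to Tamagawa [T5], after Raynaud [Ra2] and Pop–Saïdi [PS].
* Yang [Ya] and Hu–Yang–Zong [HYZ] extended the genus $0$ theorem to stable curves and to open homomorphisms.

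We treat all smooth affine curves over all algebraically closed fields of characteristic $p$. We also show that every isomorphism of the groups is geometric.

**Theorem A.** *Let $U,U'$ be smooth connected affine curves over algebraically closed fields $k,k'$ of characteristic $p>0$. Let $\mathcal C$ be a class of finite groups that is closed under subgroups, quotients and extensions, and contains $\mathbb Z/p$ and $\mathbb Z/\ell$ for some prime $\ell\neq p$. Let $\Pi,\Pi'$ be the maximal pro-$\mathcal C$ quotients of $\pi_1(U),\pi_1(U')$, and let $\widetilde U,\widetilde U'$ be the corresponding covers.*

*For every isomorphism of profinite groups $\alpha:\Pi\to\Pi'$ there is a unique $\alpha$-equivariant isomorphism of schemes $\widetilde U\to\widetilde U'$. In particular,*
$$\operatorname{Isom}_{\rm Sch}(U,U')\longrightarrow \operatorname{Isom}(\Pi,\Pi')/\operatorname{Inn}(\Pi')$$
*is a bijection.*

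No hyperbolicity is assumed. Both primes are needed: the maximal pro-$p$ quotient is free of rank $|k|$, and the maximal prime-to-$p$ quotient depends only on the Euler characteristic.

**Corollary B.** *The profinite group $\pi_1(U)$ determines the field $k$ and the scheme $U$, and $\operatorname{Out}(\pi_1(U))=\operatorname{Aut}_{\rm Sch}(U)$. For example,*
$$\operatorname{Out}(\pi_1(\mathbb A^1_k))\cong(k\rtimes k^\times)\rtimes\operatorname{Aut}(k).$$

This follows because $p$ is the only prime for which $\operatorname{Hom}(\pi_1(U),\mathbb F_p)$ is infinite.

**Corollary C.** *Let $U_0,U_0'$ be smooth geometrically connected affine curves over arbitrary perfect fields of characteristic $p$. Every isomorphism $\alpha:\pi_1(U_0)\to\pi_1(U'_0)$ that preserves the geometric subgroups is induced, up to conjugation, by a unique isomorphism of schemes.*

*Proof.* Theorem A gives a unique isomorphism $\phi$ of universal covers that is equivariant for the geometric subgroups. For $\sigma\in\pi_1(U_0)$, the map $\alpha(\sigma)\phi\sigma^{-1}$ has the same property, so it equals $\phi$. Hence $\phi$ descends. ∎

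The proof uses continuous families of wildly ramified covers. It does not settle the conjecture for projective curves or for tame fundamental groups.

**Outline.** There are three main steps.

1. We recover the completed local fields at the cusps (§§2–3). For finite residue fields, local reconstruction from the ramification filtration is due to Mochizuki [Mo1] and Abrashkin [Ab]. Like Abrashkin, we use extensions of nilpotency class two. This step lets us parametrize the Artin–Schreier covers of both curves by one algebraic variety.
2. In that variety, the group detects the loci where further covers fail to be ordinary. From these loci we show that corresponding covers have isogenous Jacobians (§§5–6). The use of Raynaud's theta divisor in this subject comes from [Ra2, PS, T5].
3. A fourth moment computation recovers the curve from these isogenies (§§4, 7). The moment method is that of Larsen and Katz [Ka]. Booher and Voloch [BV] use a related Fourier inversion to recover curves from $L$-functions.

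## 2. Cusps and conductors

Write $\wp f=f^p-f$. For $K=k((t))$ put $H(K)=K/\wp K$. We identify the class $[f]$ with the Galois character $\sigma\mapsto\sigma y-y$, where $\wp y=f$. The *conductor* $\operatorname{sw}\chi$ of a nonzero class is the least pole order of a representative. It is positive and prime to $p$. We put $\operatorname{sw}0=0$. The function $\operatorname{sw}$ is ultrametric.

For an open subgroup $\Delta\subset\Pi$, let $U_\Delta$ be the corresponding cover and $Y_\Delta$ its smooth compactification. The points $y\in Y_\Delta\setminus U_\Delta$ are the *cusps*, and $K_y$ is the completed function field at $y$. There is an exact sequence
$$0\to H^1(Y_\Delta,\mathbb F_p)\to\operatorname{Hom}(\Delta,\mathbb F_p)\to\bigoplus_yH(K_y)\to0. \tag{2.1}$$
Surjectivity holds because Frobenius minus the identity is surjective on $H^1(Y_\Delta,\mathcal O)$.

A cusp $\tilde y$ of $\widetilde U$ is a compatible system of cusps. Its stabilizer $I_{\tilde y}\subset\Pi$ is the Galois group of the union $\widetilde K_{\tilde y}$ of the fields $K_y$. By (2.1), this union has no Galois extension of degree $p$. Each of its finite subextensions is some $K_y$, since every open subgroup of $I_{\tilde y}$ has the form $I_{\tilde y}\cap\Delta$.

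A prime denotes the object attached to $\alpha(\Delta)$. We also write $\alpha$ for the map $\chi\mapsto\chi\circ\alpha^{-1}$ on characters. The following is essentially in [T2], and we include a short proof.

**Proposition 2.1.** *The isomorphism $\alpha$ induces an equivariant bijection $\tilde y\mapsto\tilde y'$ of cusps, so $\alpha(I_{\tilde y})=I_{\tilde y'}$. The induced maps $H(K_y)\to H(K'_{y'})$ preserve conductors. The curves $Y_\Delta$ and $Y'_\Delta$ have the same genus.*

*Proof.* Put $b(\Delta)=\dim\operatorname{Hom}(\Delta,\mathbb F_\ell)-1$, the negative of the Euler characteristic of $U_\Delta$. For $0\ne\chi\in\operatorname{Hom}(\Delta,\mathbb F_p)$, the Riemann–Hurwitz formula gives
$$b(\ker\chi)=p\,b(\Delta)+(p-1)\|\chi\|,\qquad \|\chi\|:=\sum_y\operatorname{sw}_y\chi.$$
So $\alpha$ preserves $\|\cdot\|$, and by (2.1) it induces an isometry $\bigoplus H(K_y)\to\bigoplus H(K'_{y'})$.

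A nonzero element of this sum lies in a single summand if and only if it cannot be written as $\chi_1+\chi_2$ with both terms nonzero and $\|\chi_1+\chi_2\|=\|\chi_1\|+\|\chi_2\|$. Two such elements lie in different summands if and only if their norms add. Thus $\alpha$ matches the summands and preserves conductors.

For $\Delta_1\subset\Delta$, a cusp $y_1$ lies above $y$ exactly when the component $H(K_y)\to H(K_{y_1})$ of restriction is nonzero. So the bijections of cusps are compatible with inclusions. They are also compatible with conjugation. Finally, $b(\Delta)$ and the number of cusps determine the genus. ∎

## 3. Recovering the local fields

**Theorem 3.1.** *Let $K=k((t))$ and $K'=k'((t'))$. Let $\widetilde K/K$ and $\widetilde K'/K'$ be Galois, with groups $I,I'$, and suppose that $\widetilde K,\widetilde K'$ have no Galois extension of degree $p$. Let $\alpha:I\to I'$ be an isomorphism such that $H(L)\to H(L')$ preserves conductors for all corresponding finite subextensions $L,L'$. Then there is a unique $\alpha$-equivariant isomorphism of valued fields $\iota:\widetilde K\to\widetilde K'$.*

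*Proof.* Put $\mathcal O=k[[t]]$, $h=-\operatorname{ord}_K$ and $\partial=t\,d/dt$. Extend $h$ and $\partial$ to $\widetilde K$.

Let $L/K$ have degree $d$ and uniformizer $s$, and put $\delta=\operatorname{ord}_L(\operatorname{dlog}t/\operatorname{dlog}s)$. For $\phi\in L$,
$$\operatorname{sw}_L[\phi]\le\max\{d\,h(\partial\phi)-\delta,\ d\,h(\phi)/p,\ 0\}, \tag{3.1}$$
with equality if the first entry exceeds the other two. Indeed, write $\phi=\phi_0+\phi_1^p$, where $\phi_0$ involves only exponents of $s$ prime to $p$. Then $[\phi]=[\phi_0]+[\phi_1]$. The pole order of $\phi_0$ is the first entry, and that of $\phi_1$ is at most the second.

**Step 1: a pairing.** Fix $w\geq1$ and put $R=k[[t^p]]/(t^{pw})$. For a multiple $n\ge 2pw$ of $p$, let $W_n$ be the group of classes in $H(K)$ of conductor at most $n$, modulo those of conductor at most $n-pw$. Since $n/p\le n-pw$,
$$W_n=t^{-n}\mathcal O\big/\big(t^{-n+pw}\mathcal O+t^{-n}k[[t^p]]\big).$$
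This is a free $R$-module with basis $t^{-n+i}$, $1\le i\le p-1$.

Let $\kappa:K\to K^p$ retain the terms whose exponents are divisible by $p$. Take multiples $m,n$ of $p$ with $m\ge2p(w+1)$ and $n\ge2m$. Define
$$W_n\times W_m\to R,\qquad \langle f,g\rangle=t^{n+m-p}\,\kappa(f\,\partial g).$$
This pairing is $R$-bilinear. It is perfect, since $\langle t^{-n+i},t^{-m+j}\rangle$ is $j$ when $i+j=p$ and $0$ otherwise.

**Step 2: $\alpha$ preserves the relations $\sum_i\langle f_i,g_i\rangle=0$.** Take finitely many $f_i\in t^{-n}\mathcal O$ and $g_i\in t^{-m}\mathcal O$. Put
$$\omega=\sum f_i\,\partial g_i,\qquad r=n+m-p(w+1)\ \ge\ n+m/2 .$$
The relation holds if and only if $h(\kappa\omega)\le r$.

Choose $y_i$ with $\wp y_i=g_i$, and let $L$ be the extension they generate. By the conductor-discriminant formula, $\delta$ is the sum of the conductors of the characters of $\operatorname{Gal}(L/K)$. So $\alpha$ preserves $\delta$, and $\delta\le dm$. In particular,
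$$dr-\delta\ \ge\ d(n+m)/2. \tag{3.2}$$

Consider the continuous functions $c:I\to\mathbb F_p$ satisfying
$$c(\sigma\tau)=c(\sigma)+c(\tau)+\sum_i[f_i](\sigma)\,[g_i](\tau).$$
One of them is $c(\sigma)=\sigma z-z-\sum[g_i](\sigma)x_i$, where $\wp x_i=f_i$ and $\wp z=\sum f_iy_i$. Any two differ by a character. Hence their restrictions to $\operatorname{Gal}(\widetilde K/L)$ are exactly the classes $[\sum f_iy_i+b]\in H(L)$ with $b\in K$.

It suffices to prove the following, because its second condition is preserved by $\alpha$:

*$h(\kappa\omega)\le r$ if and only if one of these restrictions has conductor at most $dr-\delta$.*

Choose $b_0\in t^{-n-m}\mathcal O$ with $\partial b_0=\omega-\kappa\omega$, and put $\phi=\sum f_iy_i+b_0$. Since $\partial y_i=-\partial g_i$,
$$\partial\phi=\sum y_i\,\partial f_i-\kappa\omega,\qquad h(y_i\,\partial f_i)\le n+m/p\le r,\qquad h(\phi)\le n+m.$$
If $h(\kappa\omega)\le r$, then (3.1) and (3.2) give $\operatorname{sw}_L[\phi]\le dr-\delta$.

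Suppose instead that $j=h(\kappa\omega)>r$. Then $p\mid j$, and the same formulas give $\operatorname{sw}_L[\phi]=dj-\delta$. Let $[b]\in H(K)$ have conductor $j_1$, and apply (3.1) to a representative of least pole order. If $j_1\le r$, then $\operatorname{sw}_L[b]\le dr-\delta$. If $j_1>r$, then $j_1>2m$, so $\operatorname{sw}_L[b]=dj_1-\delta$. This differs from $dj-\delta$ because $p\nmid j_1$. In both cases $\operatorname{sw}_L[\phi+b]>dr-\delta$, as required.

**Step 3: the ring structure.** By Step 2 there is an additive bijection $\beta:R\to R'$ with $\langle\alpha f,\alpha g\rangle=\beta\langle f,g\rangle$. For $a\in R$,
$$(\beta a\beta^{-1})\langle\alpha f,g'\rangle=\langle\alpha(af),g'\rangle\qquad(g'\in W'_m).$$
The right side is $R'$-linear in $g'$. Taking $\alpha f$ to be a basis vector, we see that $\beta a\beta^{-1}$ is multiplication by an element $\rho(a)\in R'$.

The map $\rho$ is a ring homomorphism, and it is bijective by symmetry. By perfectness, $\alpha$ is $\rho$-semilinear on $W_n$, and likewise on $W_m$. Either property determines $\rho$. So $\rho$ is independent of $(n,m)$, and is compatible with increasing $w$.

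Passing to the limit and taking $p$-th roots gives an isomorphism of valued fields $\iota_K:K\to K'$ with the following property. For each $w$ and all sufficiently large multiples $n$ of $p$, if $f,f'$ have pole order at most $n$ and $\alpha[f]=[f']$, then
$$\operatorname{sw}\big(\alpha[a^pf]-[\iota_K(a)^pf']\big)\le n-pw\qquad(a\in\mathcal O). \tag{3.3}$$
This property determines $\iota_K$.

**Step 4: compatibility.** The same construction gives $\iota_L$ for every finite subextension $L$. We claim that $\iota_L|_K=\iota_K$.

Let $d=[L:K]$ and $a\in\mathcal O$, and put $b=\iota_L(a)-\iota_K(a)$. Take $f'=(t')^{1-n}$. Apply (3.3) over $K$ with parameters $(n,w)$, and over $L$ with parameters $(dn,dw)$. We get $\operatorname{sw}_{L'}[b^pf']\le d(n-pw)$ for large $n$. If $b\ne0$, then (3.1) shows that this conductor equals $d(n-1)-p\operatorname{ord}_{L'}b-\delta'$ for large $n$. For large $w$ these statements are contradictory, so $b=0$.

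The same argument applies to any pair of nested subextensions, so the $\iota_L$ glue to an isomorphism $\iota$. If $L/K$ is Galois and $\sigma\in I$, then $\alpha(\sigma)\iota_L\sigma^{-1}$ also satisfies (3.3), so it equals $\iota_L$. Hence $\iota$ is equivariant. Any equivariant isomorphism of valued fields induces $\alpha$ on each $H(L)$ and therefore satisfies (3.3). This proves uniqueness. ∎

## 4. Families of Artin–Schreier covers

Let $Y/k$ be a smooth projective connected curve of genus $g\ge2$. Let $S\subset Y$ be finite with $|S|\ge2$, and put $V=Y\setminus S$. Fix $n\ge20g$ prime to $p$.

A *large family* is a finite-dimensional vector space $E$, viewed as an affine space, with a linear map $E\to H^0(Y,\mathcal O(nS))$, $e\mapsto f_e$, such that:

* the cokernel has dimension at most $g$;
* the open set $T\subset E$ where $f_e$ has a pole of order exactly $n$ at every point of $S$ is nonempty.

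For $e\in T$ and $c\in H^1(Y,\mathbb F_p)$, let $\pi:Y_{e,c}\to Y$ be the $\mathbb F_p$-cover with class $[f_e]+c$. For fixed $c$ these curves form a smooth projective family over $T$. Indeed, étale locally along $S\times T$, the class $c$ is trivial and $f_e=s^{-n}$ for a relative parameter $s$.

Fix a nontrivial character $\psi:\mathbb F_p\to\overline{\mathbb Q}_\ell^\times$. The corresponding eigenspace of $H^1(Y_{e,c},\overline{\mathbb Q}_\ell)$ defines a lisse sheaf $\mathcal F_c$ on $T$, with stalks
$$H^1_c\big(V,\mathcal L_\psi([f_e]+c)\big).$$
Its rank is $2g-2+(n+1)|S|$, and it is semisimple by Deligne [De, 3.4.13]. Its dual is obtained by inverting $\psi$, and it is symplectic if $p=2$. We ignore Tate twists.

Define $v:V\to E^\vee$ by $v(x)(e)=f_e(x)$. A *relation* is a nonzero formal sum $\sum a_i[x_i]$ of at most six points of $V(k)$, with $a_i\in\mathbb F_p$ and $\sum a_iv(x_i)=0$.

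**Lemma 4.1.** *All relations are supported in one finite set $\Xi\subset V(k)$. The map $v$ is birational onto its image. The map $(x_1,x_2)\mapsto v(x_1)-v(x_2)$ has finite fibres away from $0$, and its fibre over $0$ is the union of the diagonal and a finite set.*

*Proof.* A relation defines a functional on $H^0(Y,\mathcal O(nS))$ that kills the image of $E$. So the span of these functionals is generated by at most $g$ relations. Let $\Xi$ be the union of their supports. By Riemann–Roch, evaluations at any $6(g+1)$ distinct points of $V$ are linearly independent. Hence every relation is supported in $\Xi$.

Thus there are only finitely many relations. This gives the assertions about fibres, and shows that $v$ is generically injective. It is separable because $df_e\ne0$ for $e\in T$. ∎

**Lemma 4.2.** *Suppose that $E$ also parametrizes a large family on $(Y',S')$, with the same open set $T$. Let $\mathcal F=\mathcal F_c$ and $\mathcal F'=\mathcal F'_{c'}$, and put*
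$$\Sigma=\{(x_1,x_2,x_3,x_4)\in V^2\times V'^2:\ v(x_1)-v(x_2)=v'(x_3)-v'(x_4)\}.$$
*Then $\dim\Sigma\le2$. The dimension of $\operatorname{Hom}_{\pi_1(T)}(\operatorname{End}\mathcal F,\operatorname{End}\mathcal F')$ is at most the number of two-dimensional irreducible components of $\Sigma$.*

*Proof.* Lemma 4.1 gives $\dim\Sigma\le2$. Put $N=\dim E$. On $V^2\times V'^2\times E$, let $\mathcal M$ be the tensor product of the four Artin–Schreier sheaves, taken with signs $+,-,-,+$. We compute $H_c^{2N+4}(\mathcal M)$ in two ways.

The Artin–Schreier sheaf of a nonzero linear form on $E$ has no compactly supported cohomology. Integrating over $E$ first therefore gives $H^4_c(\Sigma,\mathcal L)$ for a lisse sheaf $\mathcal L$ of rank one. Its dimension is at most the number of two-dimensional components.

Integrating over the curves first gives a complex $\mathcal K$ on $E$ with
$$\mathcal K|_T=(\operatorname{End}\mathcal F\otimes\operatorname{End}\mathcal F')[-4].$$
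Its stalks lie in degrees at most $8$. They lie only in degree $4$ unless $[f_e]+c$ or $[f'_e]+c'$ vanishes.

If $[f_e]+c=0$, then at a chosen point of $S$ the coefficient of $t^{-j}$ in $f_e$ vanishes whenever $n/2<j\le n$ and $p\nmid j$. These are at least $g+3$ independent conditions on $H^0(Y,\mathcal O(nS))$, hence at least three on $E$. The same holds for $f'_e$. Therefore $H^i_c(E\setminus T,\mathcal K)=0$ for $i>2N+2$. So our group equals $H^{2N}_c(T,\operatorname{End}\mathcal F\otimes\operatorname{End}\mathcal F')$, and Poincaré duality finishes the proof. ∎

**Proposition 4.3.** *The sheaf $\mathcal F=\mathcal F_c$ is irreducible on every open subgroup of $\pi_1(T)$.*

*Proof.* Apply Lemma 4.2 with both families equal. On $\Sigma$, the formal sum $[x_1]-[x_2]-[x_3]+[x_4]$ is either zero or a relation.

If it is a relation, some $x_i$ lies in $\Xi$, and every point outside $\Xi$ that occurs does so at least twice. This locus has dimension at most one. If the sum is zero, the four points coincide in pairs. This gives two components for odd $p$ and three for $p=2$.

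For odd $p$, decompose $\operatorname{End}\mathcal F$ into the scalars and the traceless part. For $p=2$, decompose it into the scalars, $\operatorname{Sym}^2\mathcal F$ and the primitive part of $\bigwedge^2\mathcal F$. The bound shows that these summands are irreducible and pairwise nonisomorphic. In particular $\mathcal F$ is irreducible.

Let $G$ be the Zariski closure of the monodromy group, and suppose that $G^0$ acts reducibly. Then $(\operatorname{End}\mathcal F)^{G^0}$ contains a nonscalar summand. An element of the general linear group (the symplectic group if $p=2$) that acts trivially on such a summand is scalar. So $\operatorname{End}\mathcal F$ has finite monodromy. We show that this is impossible.

Choose a connected finite étale cover of $T$ that trivializes $\operatorname{End}\mathcal F$, and a $k$-point on it. Spread out all the data over a normal finitely generated $\mathbb F_p$-algebra $R\subset k$, so that the geometric fibres are large families. On the spread-out cover, $\operatorname{End}\mathcal F$ is pulled back from $\operatorname{Spec}R$: this holds on the generic fibre, hence everywhere by normality. Passing to a closed fibre gives a large family over a finite field for which $\mathcal F$ has finite geometric monodromy modulo scalars. By the first part of the proof, $\mathcal F$ is still geometrically irreducible.

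Take a closed point $e$ of this fibre. Its Frobenius normalizes the finite projective monodromy group, so a power centralizes that group. By Schur's lemma a further power is scalar. Hence all Frobenius eigenvalues on $\mathcal F_e$ have the same $p$-adic valuation.

The characteristic polynomials for the different $\psi$ have coefficients in $\mathbb Q(\zeta_p)$ and are Galois conjugate. This field has only one prime above $p$. So the Prym variety of $Y_{e,c}\to Y$ has a single slope, necessarily $1/2$. But by the Deuring–Shafarevich formula [Cr], its $p$-rank is $(p-1)(\gamma-1+|S|)>0$, where $\gamma$ is the $p$-rank of $Y$. This is a contradiction. ∎

## 5. Theta divisors

Let $X$ be a smooth projective connected curve of genus at least two over an algebraically closed field of characteristic $p$. Let $F$ be its absolute Frobenius and $\mathcal B=F_*\mathcal O_X/\mathcal O_X$. Raynaud [Ra1] proved that
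$$\{Q\in\operatorname{Jac}X:\ H^0(X,\mathcal B\otimes Q)\ne0\}$$
is the support of an effective divisor $\Theta_X$, algebraically equivalent to $p-1$ times the principal polarization. In families, this set is locally the zero set of a determinant.

Call a point $Q$ of $\ell$-power order *ordinary* if $p^iQ\notin\Theta_X$ for all $i\ge0$. We identify $\operatorname{Jac}X[\ell^\infty]$ with $\operatorname{Hom}(\pi_1(X),\mu_{\ell^\infty})$ by Kummer theory.

**Lemma 5.1.** *Whether $Q$ is ordinary depends only on the maximal pro-$\mathcal C$ quotient of $\pi_1(X)$ and on the character $\chi$ corresponding to $Q$.*

*Proof.* The space $H^0(\mathcal B\otimes Q)$ is the kernel of $F:H^1(Q)\to H^1(Q^{\otimes p})$. Choose $q=p^r$ with $Q^{\otimes(q-1)}$ trivial. Then $Q$ is ordinary exactly when $F^r$ is bijective on $H^1(Q)$.

The Artin–Schreier sequence for $F^r-1$ identifies the stable rank of this operator with $\dim_{\mathbb F_q}H^1(\pi_1(X),\mathbb F_q(\chi))$. So $Q$ is ordinary exactly when this dimension is $g(X)-1$ for $\chi\ne1$, or $g(X)$ for $\chi=1$. Both the dimension and the genus can be computed from the pro-$\mathcal C$ quotient. ∎

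**Lemma 5.2.** *Let $\pi:X\to Y$ be a ramified $\mathbb F_p$-cover, with $Y$ of genus $g\ge2$. No irreducible component of $\Theta_X$ is stable under translation by the Prym variety $P$.*

*Proof.* The map $\pi^*:\operatorname{Jac}Y\to\operatorname{Jac}X$ is a closed immersion. Indeed, suppose that a line bundle on $Y_R$ becomes trivial on $X_R$, for a $k$-algebra $R$. The Galois group acts on a generator through a character with values in $R^\times$. Evaluation at a ramification point shows that the character is trivial, so the generator descends.

By duality, the norm map $\operatorname{Nm}$ is smooth with kernel $P$. So a $P$-stable component has the form $\operatorname{Nm}^*D$, with $D$ a nonzero effective divisor on $\operatorname{Jac}Y$.

Let $\theta$ be the principal polarization of $\operatorname{Jac}Y$. The divisor $\Theta_X-\operatorname{Nm}^*D$ is effective, hence nef. Its pullback $p(p-1)\theta-p^2D$ under $\pi^*$ is nef too. Adding $p\theta$ shows that $\theta-D$ is ample. Riemann–Roch now gives $g!\le(\theta-D)^g<\theta^g=g!$, a contradiction. ∎

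The next lemma is proved by Boxall's argument [Bo].

**Lemma 5.3.** *Let $A$ be an abelian variety over an algebraically closed field of characteristic $p$. The Zariski closure of any subset of $A[\ell^\infty]$ is a finite union of torsion translates of abelian subvarieties. In particular, the points of $A[\ell^\infty]$ that have a prime-to-$\ell$ multiple in a given proper closed subset lie in finitely many proper closed subgroups.*

*Proof.* Let $Z$ be an irreducible component of the closure. After dividing by its stabilizer, we may assume that no nonzero point stabilizes $Z$. We must show that $Z$ is a point.

Choose a finitely generated field $k_1$ over which $A$, $Z$ and the points of $A[\ell^2]$ are defined. The group $A(k_1)[\ell^\infty]$ is finite. Galois acts on $A[\ell^\infty]$ through a pro-$\ell$ group. So for any $M\in Z\cap A[\ell^\infty]$ that is not $k_1$-rational, there is a Galois element $\sigma$ with $\sigma M\ne M=\sigma^\ell M$.

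Since $\sigma\equiv1\pmod{\ell^2}$, the operator $1+\sigma+\dots+\sigma^{\ell-1}$ is $\ell$ times a unit. Hence $Q=\sigma M-M$ is a nonzero point of $A[\ell]$, and $M\in Z\cap(Z-Q)$. These finitely many intersections are proper closed subsets of $Z$. Since the $\ell$-power torsion is dense in $Z$, it follows that $Z$ is a point. ∎

Now fix a large family on $(Y,S)$ and put $J=\operatorname{Jac}Y$. For $a\ge0$, let $T_a\to T$ be the finite étale cover parametrizing triples
$$(e,c,M),\qquad c\in H^1(Y,\mathbb F_p),\quad M\in\operatorname{Jac}(Y_{e,c})[\ell^a].$$
Let $D_a\subset J\times T_a$ be the closed set of $(L,e,c,M)$ with $\pi^*L+M\in\Theta_{Y_{e,c}}$. Multiplication of $M$ by $p$ permutes the components of $T_a$. Call a component $C$ *bad* if $J\times p^iC\subset D_a$ for some $i$, and *good* otherwise.

Let $Z_a\subset J\times T$ be the image of the part of $D_a$ over the good components. It is closed and of pure codimension one, or empty. Write $Z_a(L)\subset T$ for its fibre over $L$. For $L\in J[\ell^\infty]$ and $e\in T(k)$, put
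$$\nu_{a,L}(e)=\#\{(c,M):\ (e,c,M)\in T_a,\ \pi^*L+M\text{ is ordinary}\}.$$
Bad components never contribute to this number. All points of the good components above $e$ contribute exactly when $e$ lies in no $Z_a(p^iL)$. Therefore, if $Z_a(p^iL)\ne T$ for every $i$, then
$$\{e:\nu_{a,L}(e)<\max\nu_{a,L}\}=\bigcup_iZ_a(p^iL). \tag{5.1}$$
The union is finite.

The next lemma says that these hypersurfaces vary with $L$ along every nonzero abelian subvariety.

**Lemma 5.4.** *For every nonzero abelian subvariety $B\subset J$, some $Z_a$ has an irreducible component that dominates $J$ and is not stable under translation by $B$.*

*Proof.* Suppose not. Then each component of each $Z_a$ is $B$-stable or has the form $D\times T$, with $D$ a divisor on $J$. Since $T_a\to T$ is finite and $B$ is connected, each component of $D_a$ over a good component $C$ is $B$-stable or has the form $D\times C$.

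Let $\eta$ be a geometric generic point of $T$. Let $A=\operatorname{Jac}Y_{\eta,0}$, with Raynaud divisor $\Theta$ and Prym subvariety $P$. Identify $J_\eta$ with its image under $\pi^*$. Choose a complete irreducible curve $C_0\subset B$ over $k$. Since $\Theta$ is ample, some component $\Theta_1$ has positive degree on $C_0$. It then meets every translate of $C_0$.

Let $\Gamma$ be an open subgroup of the absolute Galois group of $k(T)$ that preserves $\Theta_1$ and fixes $A[\ell^2]$ pointwise. Let
$$N_0=\{M\in A:\ C_0+M\subset\Theta\},$$
a proper closed subset of $A$.

Suppose that $M\in A[\ell^a]$ has no prime-to-$\ell$ multiple in $N_0$. Then $(\eta,0,M)$ lies on a good component. Choose $L\in C_0$ with $L+M\in\Theta_1$. A component of $D_a$ through $(L,\eta,0,M)$ cannot be $B$-stable, because $M\notin N_0$. So it has the form $D\times C$, and $C_0\not\subset D$ for the same reason. Thus $L$ lies in the finite set $C_0\cap D$, and is a $k$-point. It is fixed by $\Gamma$, so
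$$L+\sigma M\in\Theta_1\quad\text{for all }\sigma\in\Gamma. \tag{5.2}$$

Take $\sigma\in\Gamma$ and let $\xi=\log\sigma\in\operatorname{End}(T_\ell A)$. Take $Q\in A[\ell^m]$. We claim that $\xi Q$ stabilizes $\Theta_1$. If it does not, then
$$N_1=\big(\Theta_1\cap(\Theta_1-\xi Q)\big)-C_0$$
is closed of dimension at most $\dim A-1$.

For large $j$ there is an $M$ with $\ell^jM=Q$ that has no prime-to-$\ell$ multiple in $N_0\cup N_1$. Indeed, the equation has $\ell^{2j\dim A}$ solutions, and by Lemma 5.3 only $O(\ell^{2j(\dim A-1)})$ of them are excluded. We have $\sigma^{\ell^j}\equiv1+\ell^j\xi\pmod{\ell^{2j}}$. For $j\ge m$ this gives $\sigma^{\ell^j}M=M+\xi Q$. Now (5.2) gives $M\in N_1$, a contradiction. This proves the claim.

By Proposition 4.3, $V_\ell P\otimes\overline{\mathbb Q}_\ell$ is a sum of irreducible $\Gamma$-modules of dimension greater than one. In each of them the images of the operators $\log\sigma$ span a nonzero submodule, hence the whole module. So the group generated by the points $\xi Q$ contains $P[\ell^\infty]$, which is dense in $P$. Thus $P$ stabilizes $\Theta_1$, contrary to Lemma 5.2. ∎

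## 6. Corresponding covers have isogenous Jacobians

Return to $\alpha:\Pi\to\Pi'$. Proposition 2.1 and Theorem 3.1 give an isomorphism $\iota_{\tilde y}:\widetilde K_{\tilde y}\to\widetilde K'_{\tilde y'}$ at each cusp. By uniqueness,
$$\iota_{\sigma\tilde y}=\alpha(\sigma)\,\iota_{\tilde y}\,\sigma^{-1}\qquad(\sigma\in\Pi). \tag{6.1}$$
Each $\iota_{\tilde y}$ carries $k=\bigcap_rK_y^{p^r}$ onto $k'$.

Fix one cusp of $U$. By (6.1), all cusps above it give the same isomorphism $k\cong k'$. **We identify $k'$ with $k$ by this isomorphism.**

For an open subgroup $\Delta$, put $Y=Y_\Delta$ and let $S\subset Y$ be the fibre over the fixed cusp. For $y\in S$ we have a $k$-linear isomorphism $\iota_y:K_y\to K'_{y'}$ that induces $\alpha$ on $H(K_y)$.

Call $\Delta$ *small* if $Y$ has genus $g\ge2$ and $|S|\ge2$. Small subgroups exist: take an Artin–Schreier cover of large conductor, and then an étale $\mathbb Z/\ell$-cover of its compactification. Open subgroups of small subgroups are small.

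For small $\Delta$, define
$$E=\{(f,f')\in H^0(Y,\mathcal O(nS))\oplus H^0(Y',\mathcal O(nS')):\ \iota_y(f)-f'\text{ is regular at }y'\text{ for all }y\in S\}.$$

**Lemma 6.1.** *For large $n$ prime to $p$, the two projections of $E$ are large families with the same open set $T$. For $e\in T(k)$, the map $\alpha$ takes $[f_e]+H^1(Y,\mathbb F_p)$ onto $[f'_e]+H^1(Y',\mathbb F_p)$.*

*Proof.* The obstruction to realizing the polar parts $\iota_y(f)$ by a function on $Y'$ is a linear map $\mathcal O(Y\setminus S)\to H^1(Y',\mathcal O)$. The target has dimension $g$, which bounds the cokernel of the first projection. The second projection is symmetric.

For large $n$, the obstruction map already attains its full image on $H^0(Y,\mathcal O((n-1)S))$. So a function with poles of order exactly $n$ can be corrected by lower-order terms to lie in the kernel. Hence $T$ is nonempty. It is the same for both families, because $\iota_y$ preserves pole orders.

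Finally, each of the two cosets consists of the characters that are unramified outside $S$, respectively $S'$, and have the prescribed restrictions there. ∎

Put $J=\operatorname{Jac}Y$ and $J'=\operatorname{Jac}Y'$. Since $\alpha$ preserves inertia groups, it induces isomorphisms $J[\ell^\infty]\to J'[\ell^\infty]$ and $V_\ell J\to V_\ell J'$.

**Proposition 6.2.** *For small $\Delta$, the isomorphism $\alpha:V_\ell J\to V_\ell J'$ belongs to $\operatorname{Hom}(J,J')\otimes\mathbb Q_\ell$.*

*Proof.* By Lemma 6.1, $\alpha$ matches the covers $Y_{e,c}$ with the covers $Y'_{e,c'}$. It matches the $\ell$-power torsion of their Jacobians, compatibly with $\pi^*$. By Lemma 5.1 it preserves ordinary points. Hence
$$\nu_{a,L}=\nu'_{a,\alpha L}\quad\text{as functions on }T(k). \tag{6.2}$$

Fix a nonzero abelian subvariety $B\subset J$. We will find a homomorphism $u:J\to A$ to an abelian variety such that
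$$u|_B\ne0,\qquad u\alpha^{-1}\in\operatorname{Hom}(J',A)\otimes\mathbb Q_\ell. \tag{6.3}$$

Choose $a$ and a component $Z^1\subset Z_a$ as in Lemma 5.4. There is a dense open set $J^\circ\subset J$ such that for $L\in J^\circ$:

* $Z_a(L)\ne T$, and $Z^1(L)$ is nonempty;
* no irreducible component $D$ of $Z^1(L)$ satisfies $(L+B)\times D\subset Z^1$.

For the second condition, note that the largest $B$-stable subset of $Z^1$ is closed of codimension at least two in $J\times T$. Its general fibre over $J$ therefore contains no hypersurface of $T$.

Let $J'^\circ\subset J'$ be the dense open set where $Z'_a(L')\ne T$. Consider the constructible set
$$\mathcal R=\{(L,L')\in J^\circ\times J'^\circ:\ \dim\big(Z^1(L)\cap Z'_a(L')\big)=\dim T-1\}.$$
It contains no dense open subset of a coset of $B\times0$. Otherwise, for some $(L,L')\in\mathcal R$, one of the finitely many components of $Z'_a(L')$ would lie in $Z^1(L+b)$ for a dense set of $b\in B$, hence for all $b$. This contradicts the choice of $J^\circ$.

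By Lemma 5.3, the closure of the $\ell$-power torsion in $\mathcal R$ has finitely many components $Q_j+B_j$, with $Q_j$ torsion and $B_j$ an abelian subvariety. The set $\mathcal R$ contains a dense open subset of each. So no $B_j$ contains $B\times0$. Multiply the quotient map $J\times J'\to A_j=(J\times J')/B_j$ by the order of $Q_j$, and write the result as
$$(L,L')\mapsto u_jL-u'_jL'.$$
Then $u_j|_B\ne0$, and $u_jL=u'_jL'$ on $Q_j+B_j$.

Suppose that $L\in J[\ell^\infty]$ satisfies $p^iL\in J^\circ$ and $p^i\alpha L\in J'^\circ$ for all $i$. By (5.1) and (6.2),
$$Z^1(L)\subset\bigcup_iZ'_a(p^i\alpha L).$$
So $(L,p^i\alpha L)\in\mathcal R$ for some $i$. Hence $u_jL=p^iu'_j\alpha L$ for some $i$ and $j$.

Take $x\in T_\ell J$ outside a suitable finite union of proper subspaces of $V_\ell J$, including the kernels of the $u_j$. By Lemma 5.3, the previous paragraph applies to the image of $x$ in $J[\ell^r]$ for all large $r$. Some index $j$ occurs for infinitely many $r$. By compactness of $\mathbb Z_\ell^\times$, there is a unit $\lambda$ with
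$$0\ne u_jx=\lambda\,u'_j\alpha x .$$

The lattice $T_\ell J$ is not covered by finitely many proper algebraic subsets of $V_\ell J$. So for some $j$ with $u'_j\alpha\ne0$, the quadratic map $x\mapsto u_jx\wedge u'_j\alpha x$ vanishes identically. Thus $u'_j\alpha x=\mu(x)u_jx$ whenever $u_jx\neq0$.

If $u_jx$ and $u_jy$ are independent, then $\mu(x)=\mu(x+y)=\mu(y)$. A nonzero homomorphism of abelian varieties has rank at least two on $V_\ell$. Hence $\mu$ is a nonzero constant, and $u'_j\alpha=\mu u_j$. This proves (6.3).

Apply (6.3) repeatedly, taking for $B$ the reduced identity component of the common kernel of the maps found so far. Their product is eventually a homomorphism $u:J\to A$ with finite kernel such that $u\alpha^{-1}\in\operatorname{Hom}(J',A)\otimes\mathbb Q_\ell$. It has a left inverse up to isogeny, so $\alpha^{-1}\in\operatorname{Hom}(J',J)\otimes\mathbb Q_\ell$. The assertion for $\alpha$ follows by symmetry. ∎

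## 7. Recovering the curve

**Proposition 7.1.** *If $\Delta$ is small and normal, there is a $\Pi/\Delta$-equivariant $k$-isomorphism $Y\to Y'$.*

*Proof.* Use the two large families of Lemma 6.1, and put $\mathcal F=\mathcal F_0$.

**Step 1: $\operatorname{End}\mathcal F\cong\operatorname{End}\mathcal F'_c$ for some $c$.** For each $e\in T(k)$ we have $\alpha[f_e]=[f'_e]+c$, where $c$ may depend on $e$. Apply Proposition 6.2 to the kernel of $[f_e]:\Delta\to\mathbb F_p$. The resulting element of $\operatorname{Hom}\otimes\,\mathbb Q_\ell$ is invertible and $\mathbb F_p$-equivariant. Equivariance is a $\mathbb Q$-linear condition and invertibility is Zariski open. So there is an $\mathbb F_p$-equivariant isogeny
$$\operatorname{Jac}Y_{e,0}\to\operatorname{Jac}Y'_{e,c}. \tag{7.1}$$

Spread out the families, for all the finitely many $c$, over a normal finitely generated $\mathbb F_p$-algebra $R\subset k$. The scheme $T_R$ is open in an affine space over $R$. So each of its closed points is a specialization of some $e\in T(k)$, and (7.1) specializes to an isogeny over $\overline{\mathbb F}_p$.

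At each closed point, therefore, the Frobenius eigenvalues on $\mathcal F$ agree up to roots of unity with those on some $\mathcal F'_c$. The eigenvalues have bounded degree over $\mathbb Q$, so one integer $m\geq1$ kills all these roots of unity. By Chebotarev's theorem,
$$\prod_c\big(\operatorname{tr}(\sigma^m\mid\mathcal F)-\operatorname{tr}(\sigma^m\mid\mathcal F'_c)\big)=0$$
for every $\sigma\in\pi_1(T_R)$.

This identity holds on the Zariski closure $G$ of the monodromy group of $\mathcal F\oplus\bigoplus_c\mathcal F'_c$. Since $G^0$ is irreducible, one factor vanishes on $G^0$. The $m$-th power map of $G^0$ is dominant, so $\mathcal F$ and this $\mathcal F'_c$ have the same character on $G^0$.

By Proposition 4.3, the two sheaves are therefore irreducible and isomorphic on an open normal subgroup of $\pi_1(T)$. By Schur's lemma they differ by a character of $\pi_1(T)$. This proves Step 1.

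**Step 2: an isomorphism of curves.** The sheaf $\operatorname{End}\mathcal F$ has at least two summands. By Step 1 and Lemma 4.2, $\Sigma$ has at least two components of dimension two. By Lemma 4.1, only one of them lies in the locus $v(x_1)=v(x_2)$, and any other dominates both $V^2$ and $V'^2$. So there is a dense open set $\Omega\subset V^2$ such that each $(x,y)\in\Omega$ satisfies
$$0\ne v(x)-v(y)=v'(a)-v'(b)\quad\text{for some }a,b\in V'\setminus\Xi'.$$

Choose an infinite sequence $x_0,x_1,\dots$ with $(x_i,x_j)\in\Omega$ for all $i>j$. For $i\geq1$ write $v(x_i)-v(x_0)=v'(a_i)-v'(b_i)$ as above. For $i>j\ge1$, also write $v(x_i)-v(x_j)=v'(a)-v'(b)$. The formal sum
$$[a_i]-[b_i]-[a_j]+[b_j]-[a]+[b]$$
is killed by $v'$ and is supported outside $\Xi'$. So it is zero, and $\{a_i,b_i\}$ must meet $\{a_j,b_j\}$.

It follows that infinitely many of these pairs contain one fixed point. Hence there are a sign $\varepsilon$ and a vector $z\in E^\vee$ such that infinitely many of the distinct points $v(x_i)$ lie in $\varepsilon v'(V')+z$. The closures of $v(V)$ and $\varepsilon v'(V')+z$ therefore coincide. Both $v$ and $v'$ are birational onto their images. We obtain a $k$-isomorphism $\phi:Y\to Y'$ with
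$$v=\varepsilon\,v'\circ\phi+z.$$

**Step 3: equivariance.** By (6.1), the group $\Pi/\Delta$ acts linearly on $E$, and $v,v'$ are equivariant. For $\sigma\in\Pi/\Delta$ put $\phi_1=\alpha(\sigma)\phi\sigma^{-1}$. Then $v=\varepsilon\,v'\circ\phi_1+\sigma z$, so $v'\circ\phi-v'\circ\phi_1$ is constant. If $\phi\ne\phi_1$, then for general $x,y$ the sum
$$[\phi x]-[\phi_1x]-[\phi y]+[\phi_1y]$$
is a relation supported on four distinct points outside $\Xi'$. This contradicts Lemma 4.1. Hence $\phi$ is equivariant. ∎

**Proof of Theorem A.** Small normal subgroups are cofinal among the open subgroups of $\Pi$. For each such $\Delta$, the set of equivariant $k$-isomorphisms $Y_\Delta\to Y'_\Delta$ is nonempty by Proposition 7.1. It is finite because the genus is at least two. Taking quotients makes these sets an inverse system, whose limit is therefore nonempty.

An element of the limit descends to an isomorphism between the compactifications of $U$ and $U'$. It preserves the cusps, which are exactly the points with nontrivial inertia. So it restricts to an $\alpha$-equivariant isomorphism $\widetilde U\to\widetilde U'$.

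For uniqueness, take any $\alpha$-equivariant isomorphism of schemes $\widetilde U\to\widetilde U'$. It descends to each $U_\Delta$. It preserves the constant field, which is the largest perfect subfield of the function field, so it extends to $Y_\Delta$. It induces $\alpha$ on $\operatorname{Hom}(\Delta,\mathbb F_p)$, so it induces the bijection of cusps in Proposition 2.1. At a cusp $\tilde y$ it must then induce $\iota_{\tilde y}$, by Theorem 3.1. The function field of $\widetilde U$ embeds in $\widetilde K_{\tilde y}$, so the isomorphism is determined by $\alpha$. ∎
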